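\documentclass[11pt,english]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{babel,amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\emb}{\operatorname{emb}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\allowdisplaybreaks

\begin{document}
\title{Spectral gap with optimal rate and Tracy--Widom fluctuations for random covering surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

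\begin{abstract}
We determine the limit law of the first new Laplacian eigenvalue of a uniformly random degree-$n$ cover $X_n$ of a closed hyperbolic surface of genus $g$. The variable $(\pi^2(g-1)n)^{2/3}(\frac14-\lambda_1^{\new}(X_n))$ converges to the Tracy--Widom distribution with $\beta=1$.

The optimal error rate for the spectral gap is therefore $n^{-2/3}$, and about $83\%$ of covers have no new eigenvalue in $[0,\frac14]$. It follows that every sufficiently large genus contains a closed hyperbolic surface with $\lambda_1>\frac14$.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Fix a closed, connected, orientable hyperbolic surface $X=\Gamma\backslash\Hy$ of genus $g$. Each homomorphism $\varphi_n:\Gamma\to S_n$ defines a degree-$n$ cover $X_n$ of $X$ with labelled fiber, and we draw $\varphi_n$ uniformly from the finite set $\mathrm{Hom}(\Gamma,S_n)$. The Laplacian of $X_n$ preserves the orthogonal complement of the functions lifted from $X$. Its eigenvalues on that complement,
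\[
\lambda_1^{\new}(X_n)\le\lambda_2^{\new}(X_n)\le\cdots,
\]
are called \emph{new}. The subject of this article is the distribution of the lowest of them as $n\to\infty$.

\subsection*{Spectral gap}

Magee, Puder and van Handel \cite{MPvH} proved that $\lambda_1^{\new}(X_n)\ge\frac14-o(1)$ with probability tending to $1$. Hide, Macera and Thomas \cite{HMTa} replaced the error by $cn^{-b}$, for an unspecified $b>0$ depending on $g$. They predicted that the true exponent is $\frac23$, and suggested that the fluctuations are those of the largest eigenvalue of the Gaussian Orthogonal Ensemble (GOE). We prove both statements.

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy point process with $\beta=1$, that is, the scaling limit of the GOE at its upper edge. The distribution function $\mathrm{TW}_1$ of $\mathfrak a_1$ is the Tracy--Widom law \cite{TW}.

\begin{thm}\label{thm:main}
Let $X$ be a closed, connected, orientable hyperbolic surface of genus $g$, and let $X_n$ be a uniformly random degree-$n$ cover. For every fixed $m$,
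\[
\left(\pi^2(g-1)n\right)^{2/3}\left(\frac14-\lambda_j^{\new}(X_n)\right)_{1\le j\le m}\longrightarrow(\mathfrak a_j)_{1\le j\le m}
\]
in distribution as $n\to\infty$.
\end{thm}

The function $\mathrm{TW}_1$ is continuous and everywhere less than $1$, so this settles the question of the error rate.

\begin{cor}\label{cor:rate}
Let $\varepsilon_n>0$. The bound $\lambda_1^{\new}(X_n)\ge\frac14-\varepsilon_n$ holds with probability tending to $1$ if and only if $n^{2/3}\varepsilon_n\to\infty$. Moreover,
\[
\Pb\left(\lambda_1^{\new}(X_n)>\tfrac14\right)\to\mathrm{TW}_1(0)\approx0.83.
\]
\end{cor}

The Bolza surface has genus $2$ and $\lambda_1>3$ \cite{Jen}. A degree-$n$ cover of it with $\lambda_1^{\new}>\frac14$ is connected and has genus $n+1$, which gives the following.

\begin{cor}\label{cor:exist}
In every sufficiently large genus there is a closed, connected hyperbolic surface with $\lambda_1>\frac14$.
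\end{cor}

\subsection{Previous works}

For random covers of a closed surface, the bound $\frac3{16}-\varepsilon$ was obtained by Magee, Naud and Puder \cite{MNP}. The bounds of \cite{MPvH,HMTa} recalled above rest on strong convergence and on the polynomial method of \cite{CGTvH}. By the same method, Kim and Tao \cite{KT} proved eigenvalue rigidity with a polynomial error whose exponent depends on the genus. Naud \cite{Nau} showed that smooth linear statistics have GOE variance if one first lets $n\to\infty$ and then shrinks the spectral window.

Closed surfaces of growing genus with $\lambda_1\to\frac14$ were first constructed by Hide and Magee \cite{HM}. Anantharaman and Monk \cite{AM} showed that this behavior is typical for the Weil--Petersson measure, and a polynomial rate in that model is given in \cite{HMTb}. The existence of surfaces of arbitrarily large area with $\lambda_1\ge\frac14$, and a Tracy--Widom law for any model of random surfaces, are both listed as open by Hatcher and Petri \cite{HP}. For random regular graphs, the analogue of Theorem \ref{thm:main} is due to Huang, McKenzie and Yau \cite{HMY}, who use Green functions. A local law for random lifts of graphs appears in \cite{HX}.

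Our proof computes the joint moments of the trace formula for test functions that see geodesics of length about $n^{1/3}$. The answer is the diagram expansion found for Wigner matrices by Feldheim and Sodin \cite{FS}, and we conclude by the Laplace transform argument of Soshnikov \cite{Sos}. Several other ideas are borrowed. Expanding fixed point counts in embedded tiled surfaces, and evaluating these by characters, is the method of Magee and Puder \cite{MP,MNP}. Truncating the character sum and realizing the remaining representations on tuples follows \cite{MPvH,Cas}. The need to remove tangles was discovered by Friedman \cite{Fri}. From Bordenave \cite{Bor} we take the use of centered permutation entries, and the device of imposing a tangle condition on each path rather than on the cover. That random matrix statistics arise from geodesics which follow each other for long stretches is an idea from physics \cite{SR}.

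The main additions are Proposition \ref{prop:emb}, which estimates embedding probabilities, with cancellation, for surfaces of size larger than $n^{1/3}$, and Lemma \ref{lem:count}, which counts geodesics in these surfaces with no loss exponential in their length.

\section{Preliminaries}

This section fixes the test functions, introduces a combinatorial model for the covers, and reduces Theorem \ref{thm:main} to a moment computation. Throughout, $n$ is large. Constants $C,c>0$, and the word ``bounded'', may depend on $X$ and on finitely many fixed parameters $t_1,\dots,t_p>0$. We write $(n)_j=n(n-1)\cdots(n-j+1)$.

\subsection{Selberg transform}

Let $\F\subset\Hy$ be a Dirichlet domain for $\Gamma$ with center $z_0$. Put
\[
V=4\pi(g-1),\quad L=\left(\frac{\pi Vn}4\right)^{1/3},\quad\Lambda=n^{0.335},\quad|\gamma|=d(z_0,\gamma z_0),\quad w(\gamma)=e^{-|\gamma|/2}.
\]
Thus $L^2$ is the scaling factor in Theorem \ref{thm:main}. Fix a smooth even function $0\le\eta\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For $t>0$ set
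\[
\phi_t(s)=\frac{e^{-s^2/4t}}{\sqrt{4\pi t}},\qquad F_t=-\phi_t',\qquad\Phi_t(u)=\frac1L\phi_t\Big(\frac uL\Big)\eta\Big(\frac u\Lambda\Big),\qquad h_t(r)=\int_{\mathbb R}\Phi_t(u)e^{iru}\dd u.
\]
Since $\Lambda/L$ grows like a power of $n$,
\begin{equation}\label{eq:h}
h_t(r)=e^{-tL^2r^2}+O\big(n^{-2}(1+|r|)^{-4}\big)\qquad\text{for }|\operatorname{Im}r|\le L^{-1}\sqrt{\log n}.
\end{equation}
The function $h_t$ is the Selberg transform (see \cite{Ber}) of
\[
k_t(\rho)=-\frac1{\sqrt2\,\pi}\int_\rho^\infty\frac{\Phi_t'(u)\dd u}{\sqrt{\cosh u-\cosh\rho}}.
\]
We have $\cosh(\rho+s)-\cosh\rho\ge(e^s-1)\sinh\rho$, with asymptotic equality as $\rho\to\infty$, and $\int_0^\infty(e^s-1)^{-1/2}\dd s=\pi$. Hence, uniformly for $\rho\ge\sqrt L$, $z\in\F$ and $\gamma\ne1$,
\begin{gather}
k_t(\rho)=L^{-2}e^{-\rho/2}\big(F_t(\rho/L)+o(1)\big),\label{eq:kasymp}\\
|k_t(d(z,\gamma z))|\le CW(\gamma),\qquad W(\gamma):=L^{-2}w(\gamma)e^{-c|\gamma|^2/L^2}\ind_{|\gamma|\le2\Lambda}.\label{eq:kbound}
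\end{gather}
From $\int_0^\infty u\dd u/\sinh(u/2)=\pi^2$ we get $(n-1)Vk_t(0)\to-2\phi_t''(0)=(4\pi t^3)^{-1/2}$. Write $\lambda_j^{\new}=\frac14+r_j^2$ and $c_t(\gamma)=\int_\F k_t(d(z,\gamma z))\dd z$. Subtracting the trace of the kernel $k_t$ on $X$ from its trace on $X_n$ gives
\begin{equation}\label{eq:trace}
\sum_jh_t(r_j)=(4\pi t^3)^{-1/2}+o(1)+\sum_{\gamma\ne1}c_t(\gamma)\big(\fix\varphi_n(\gamma)-1\big),
\end{equation}
where $\fix$ counts fixed points.

We often use the bound $\#\{\gamma:|\gamma|\le r\}\le Ce^r$. We also need its classical refinement, which goes back to Margulis.

\begin{thm}[see \cite{Rob,PP}]\label{thm:equi}
Let $x,y\in\Hy$. The number of $\gamma\in\Gamma$ with $d(x,\gamma y)\le r$ is asymptotic to $\pi e^r/V$ as $r\to\infty$. For these $\gamma$, the direction of $\gamma y$ seen from $x$ and the direction of $\gamma^{-1}x$ seen from $y$ jointly equidistribute in $S^1\times S^1$.
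\end{thm}

\subsection{Tiled surfaces}

Let $\Sigma$ be the hyperbolic surface glued from a regular $4g$-gon with angles $2\pi/4g$ according to the word $R=[a_1,b_1]\cdots[a_g,b_g]$. A homeomorphism $\Sigma\to X$ identifies $\pi_1\Sigma$ with $\Gamma$, and $X_n$ with a cover $\Sigma_n$. Every cover of $\Sigma$ is divided into copies of the polygon, called \emph{tiles}, and each vertex is surrounded by one corner of each of the $4g$ types. The cover $\Sigma_n$ has $n$ tiles and $n$ vertices. In the universal cover $\tilde\Sigma$ the edges line up into complete geodesics, called \emph{walls}. A \emph{half-plane} is always closed and bounded by a wall. Distances in covers of $\Sigma$ refer to the metric of $\Sigma$, while $|\gamma|$ still refers to $X$. All maps commute with the projections to $\Sigma$.

A \emph{patch} $Y$ is a finite union of closed tiles in some cover of $\Sigma$, viewed as a cell complex. Neither $Y$ nor the cover need be connected. Let $\emb(Y)$ be the number of embeddings $Y\to\Sigma_n$. A \emph{gap} at a vertex of $Y$ is a maximal run of consecutive corners missing from $Y$, and its size is the number of these corners. We call $Y$ \emph{convex} if all gaps have size at least $2g$.

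Equivalently, a convex patch is a compact surface made of tiles, locally isometric to $\Sigma$, with locally convex boundary. The universal cover $\tilde Y$ of each component is then an intersection of half-planes in $\tilde\Sigma$, and $Y$ is a deformation retract of a cover $\hat Y$ of $\Sigma$. The tiles common to two convex patches form a convex patch. So any set of tiles in a convex patch, for instance in $\Sigma_n$, lies in a smallest convex patch, its \emph{hull}.

A \emph{seam} of a convex patch is an embedded geodesic edge path that meets the boundary exactly in its two endpoints. Cutting along a seam gives a convex patch with the same tiles and increases the Euler characteristic $\chi$ by $1$.

\begin{lem}\label{lem:walls}
There are $\ell_0,\theta_0>0$ such that every geodesic segment of length $\ell_0$ in $\tilde\Sigma$ is crossed by a wall at an angle at least $\theta_0$. For every convex set $Z\subset\tilde\Sigma$, the intersection of the half-planes containing $Z$ lies within bounded distance of $Z$.
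\end{lem}

\begin{proof}
If the first claim failed, cocompactness would give a complete geodesic that crosses no wall, and it would lie in one tile. For the second, let $y$ be far from $Z$ and let $z$ be the nearest point of $\overline Z$. Then $Z$ lies behind the perpendicular to $[z,y]$ at $z$. A wall that crosses $[z,y]$ far from $z$, at an angle at least $\theta_0$, misses this perpendicular and so separates $y$ from $Z$.
\end{proof}

We call such a crossing \emph{transversal}. Fix a tile $T\subset\tilde\Sigma$ with center $o$. A \emph{gallery} is a path of tiles that crosses one edge at a time. A gallery \emph{reads} $\gamma$ if it lifts to a gallery from $T$ to $\gamma T$. If it starts at the tile $x$, we denote its last tile by $x\gamma$. This is a right action of $\Gamma$ on the tiles of any cover, and it determines the cover.

For each $\gamma$, \emph{the gallery of $\gamma$} is the one traced by a fixed small generic perturbation of $[o,\gamma o]$. It crosses each wall at most once, so it stays in any convex union of tiles that contains its ends. Its subgalleries are uniform quasi-geodesics for the metric of $X$. Hence, by the Morse lemma, if a subgallery reading $\delta$ is split into parts reading $\delta_1,\dots,\delta_j$, then
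\begin{equation}\label{eq:morse}
|\delta_1|+\dots+|\delta_j|\le|\delta|+Cj.
\end{equation}

Let $D_\gamma$ be the intersection of all half-planes that contain the $1$-neighborhood of $[o,\gamma o]$. By Lemma \ref{lem:walls}, it is a convex disc within bounded distance of $[o,\gamma o]$. Using transversal walls at large but bounded spacing, fix disjoint seams of bounded length that cut $D_\gamma$ into parts of bounded diameter. We call them the \emph{joints} of $D_\gamma$. All but finitely many $D_\gamma$ have a joint. Cutting along a set $S$ of joints gives a patch $D_{\gamma,S}$ with $|S|+1$ components, called \emph{pieces}. Each piece carries a subgallery of the gallery of $\gamma$ and lies within bounded distance of it.

\subsection{Diagrams and the Airy process}

Following \cite{FS}, a \emph{diagram} $\mathcal D$ is a finite graph, possibly disconnected, with leaves labelled $1,\dots,p$ and all other vertices trivalent, together with $p$ non-backtracking walks. The $a$-th walk goes from leaf $a$ back to leaf $a$, and together the walks traverse every edge exactly twice. At a trivalent vertex, each of the three turns is then made once. The \emph{order} of $\mathcal D$ is $\kappa=-\chi(\mathcal D)\ge0$, so there are $3\kappa+2p$ edges and $2\kappa+p$ trivalent vertices. Given edge lengths $s=(s_e)$, let $\ell_a(s)$ be the length of the $a$-th walk, and put
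\[
\mathcal M(t_1,\dots,t_p)=\sum_{\mathcal D}\int_{\mathbb R_+^{3\kappa+2p}}\prod_{a=1}^p2F_{t_a}(\ell_a(s))\dd s.
\]
Sums of this kind are controlled by the following estimate, obtained by comparison with an integral:
\begin{equation}\label{eq:gauss}
\sum_{\ell_1,\dots,\ell_E\ge1}e^{-c(\ell_1+\dots+\ell_E)^2/L^2}\le\big(CL/\sqrt E\big)^E.
\end{equation}
The right side is read as $1$ for $E=0$, and is increasing in $E$ for $E\le L^2$.

Let $A$ be a symmetric $n\times n$ matrix with zero diagonal and independent uniform signs above the diagonal. Let $\mu_1\ge\mu_2\ge\cdots$ be its eigenvalues.

\begin{thm}[{\cite{Sos}, see also \cite[\S I.2]{FS}}]\label{thm:sos}
For each fixed $m$, the vector $(n^{1/6}\mu_j-2n^{2/3})_{j\le m}$ converges in distribution to $(\mathfrak a_j)_{j\le m}$.
\end{thm}

The next criterion is in essence contained in \cite{FS,Sos}. We include a proof in order to fix the normalization.

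\begin{lem}\label{lem:criterion}
For each $n$, let $y_1\le y_2\le\cdots$ be random real numbers, let $(Z_t)_{t>0}$ be random variables, and let $\mathcal E_n$ be an event, with $\Pb(\mathcal E_n)\to1$. Suppose that for each $t>0$, uniformly on $\mathcal E_n$,
\[
\sum_je^{-ty_j}=(4\pi t^3)^{-1/2}+Z_t+o(1),
\]
and that $\E[Z_{t_1}\cdots Z_{t_p}]\to\mathcal M(t_1,\dots,t_p)$ for all $p$ and all $t_a>0$. Then $(-y_j)_{j\le m}\to(\mathfrak a_j)_{j\le m}$ in distribution for each $m$.
\end{lem}

\begin{proof}
We first show that $A$ provides an example of the hypotheses, with $\mathcal M$ finite. In this proof only, take $L=n^{1/3}$. Put $q=n-2$ and $\mu_j=2\sqrt q\cos\theta_j$ with $\operatorname{Re}\theta_j\in[0,\pi]$. For $\mu_j>0$ let $y_j=L^2\theta_j^2$. By Theorem \ref{thm:sos}, applied to $\pm A$, these points satisfy the conclusion of the lemma, and with probability tending to $1$ all $|\operatorname{Im}\theta_j|\le L^{-1}\sqrt{\log n}$. On that event, Poisson summation and \eqref{eq:h} give
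\[
\sum_je^{-ty_j}=\sum_j\sum_{m\in\mathbb Z}\Phi_t(m)e^{im\theta_j}+o(1).
\]
Let $A_m(x,y)$ be the sum, over non-backtracking walks of length $m$ from $x$ to $y$ in the complete graph, of the product of the entries of $A$ along the walk. The Chebyshev polynomials of the second kind satisfy $U_m(A/2\sqrt q)=q^{-m/2}\sum_{0\le i\le m/2}A_{m-2i}$ \cite[\S II.1]{FS}. So the double sum equals
\[
\sum_{m\ge0}\alpha_t(m)q^{-m/2}\operatorname{Tr}A_m,\qquad\alpha_t(m)=\sum_{i\ge0}q^{-i}\big(\Phi_t(m+2i)-\Phi_t(m+2i+2)\big).
\]
Here $\alpha_t(m)=L^{-2}(2F_t(m/L)+o(1))$ and $|\alpha_t(m)|\le CL^{-2}e^{-cm^2/L^2}\ind_{m\le\Lambda}$. The term $m=0$ tends to $-2\phi_t''(0)=(4\pi t^3)^{-1/2}$. Let $Z_t$ be the sum of the other terms.

The moment $\E\prod_a\operatorname{Tr}A_{m_a}$ counts tuples of walks that use each edge an even number of times. Pair the traversals of each edge, and glue $p$ based cycles of lengths $m_a$ accordingly. This gives a graph of Euler characteristic $-\kappa\le0$ with vertices labelled in $[n]$. After multiplication by $q^{-\sum m_a/2}$, the number of its labellings is $(1+o(1))n^{-\kappa}$. Its only leaves are base points. Suppressing the other vertices of degree two therefore leaves at most $3\kappa+2p$ edges, with equality exactly when the result is a diagram. There are at most $C^{\kappa+1}(\kappa+1)^\kappa$ possible results: choose a plane spanning forest, the at most $\kappa+p$ remaining edges, their twists, and the starting points of the walks.

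By \eqref{eq:gauss}, a given $\kappa$ contributes at most $C^{\kappa+1}(\kappa+1)^{-\kappa/2}$ to $\E\prod Z_{t_a}$. For fixed $\kappa$, we may discard graphs that are not diagrams, diagrams with an edge of length less than $3$, and non-injective labellings, at a cost of $o(1)$. Each remaining labelled graph corresponds to exactly one tuple of walks. The resulting Riemann sums converge to $\mathcal M$.

Now take any sequence satisfying the hypotheses, and let $\xi_n=\ind_{\mathcal E_n}\sum_j\delta_{y_j}$. By Cauchy--Schwarz, the joint moments of the variables $\int e^{-ty}\dd\xi_n$ have the same finite limits as in the example. Hence $(\xi_n)$ is tight. The contribution of $|y|>r$ to $\E\int e^{-ty}\dd\xi_n$ is $O(e^{-tr/2})$, by comparison with the parameters $t/2$ and $3t/2$. So no mass escapes, and the moments pass to subsequential limits. The moment measures of any such limit have the same Laplace transforms as those of $\sum_j\delta_{-\mathfrak a_j}$, and are therefore equal to them. The Airy process is determined by its moment measures \cite{Len}, \cite[\S I.4]{FS}, and the lemma follows.
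\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We expand the moments of \eqref{eq:trace} according to the hull of the geodesics involved. Such a hull consists of a few long thin strips and a small remainder. Strips crossed once are suppressed by a cancellation, and strips crossed three or more times are suppressed by the weight $w$ once tangles have been removed. The hulls that survive correspond to diagrams.

\subsection{Embedding probabilities}

For a patch $Y$, let $\beta(Y)$ be the sum of $0.08(6-m)$ over all gaps of size $m\le3$. It vanishes if $Y$ is convex.

\begin{prop}\label{prop:emb}
Let $Y$ be a patch with at most $2n^{0.34}$ tiles.
\begin{enumerate}
\item[(a)] $\E\emb(Y)\le Cn^{\chi(Y)+\beta(Y)}$.
\item[(b)] If $Y$ is convex, then $\E\emb(Y)=n^{\chi(Y)}(1+O(n^{-0.1}))$.
\item[(c)] Suppose that $Y$ is convex and has $u$ disjoint seams of bounded length. For $\xi\in\{0,1\}^u$, let $Y_\xi$ be obtained by cutting the seams with $\xi_i=1$. Then
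\[
\Big|\sum_\xi(-1/n)^{|\xi|}\,\E\emb(Y_\xi)\Big|\le Cn^{\chi(Y)-cu}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $B=n^{0.35}$. Extend $\Theta(j)=(n)_j/n^j$ to complex arguments by the Gamma function. On $|z|\le2\sqrt n$ we have $(\log\Theta)'=O(n^{-1/2})$, so $\Theta^{\pm1}$ is bounded there. Let $G(\xi)$ be a product of boundedly many factors $\Theta(A(\xi))^{\pm1}$, where each $A$ is affine with bounded slopes and $|A(0)|\le\sqrt n$. For $u\le CB$, Cauchy's estimate for $\partial_1\cdots\partial_uG$ on polydiscs of radius $c\sqrt n/u$ gives
\begin{equation}\label{eq:diff}
\Big|\sum_{\xi\in\{0,1\}^u}(-1)^{|\xi|}G(\xi)\Big|\le C(Cn^{-0.15})^u.
\end{equation}

\emph{Step 1: character expansion.} Let $Y$ have $\vv$ vertices, $\ff$ tiles, and $\ee_s$ edges labelled by the generator $s$. Identify its vertices with a subset of $[n]$. Under $\Pb_Y$, let the $2g$ generators be independent uniform permutations of $[n]$, conditioned to contain the edges of $Y$ as arrows.

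For $0\le l\le4g$, let $\Omega_l\subset[n]$ be the set of points at which $Y$ has no corner of type $l$ (mod $4g$). It has $N=n-\ff$ elements. The $l$-th letter of $R$ restricts to a bijection $\sigma_l:\Omega_{l-1}\to\Omega_l$. Thus $R$ is an even permutation of $\Omega_0$ and fixes all other points.

Let $\chi_\lambda$ and $d_\lambda$ denote the irreducible characters of a symmetric group and their degrees. By \cite{LS}, $|\mathrm{Hom}(\Gamma,S_n)|=(n!)^{2g-1}\zeta_n$ with $\zeta_n=2+O(n^{-2})$. Since $N!\,\ind_{R=1}=\sum_{\lambda\vdash N}d_\lambda\chi_\lambda(R)$,
\begin{equation}\label{eq:frob}
\E\emb(Y)=\frac{n^{\chi(Y)}\Theta_Y}{\zeta_n}\sum_{\lambda\vdash N}d_\lambda\E_Y\chi_\lambda(R),\qquad\Theta_Y=\frac{\Theta(\vv)\Theta(\ff)}{\prod_s\Theta(\ee_s)}=1+O(n^{-0.3}).
\end{equation}

\emph{Step 2: truncation.} Let $H$ be the symmetric group on the points outside $Y$. Identify all $\Omega_l$ by bijections fixing these points, so that $H$ has index $I\le n^{\vv}$ in $S_N$. By Frobenius reciprocity, the restriction of $\lambda$ to $H$ has at most $I$ irreducible summands, each of dimension at least $d_\lambda/I$.

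The law $\Pb_Y$ is unchanged if $a_i$ and $b_i$ are multiplied by independent uniform $h,h'\in H$. Their commutator then has the form $hP_1h'P_2h^{-1}P_3h'^{-1}$. By Schur orthogonality, its average over $h,h'$ in the representation $\lambda$ is a sum of at most $I^4$ terms. Each is a product of three blocks of unitary matrices, divided by the dimensions of two summands. The average therefore has norm at most $I^6d_\lambda^{-2}$. Using two of the independent commutators, we get $d_\lambda|\E_Y\chi_\lambda(R)|\le I^{12}d_\lambda^{-2}$.

If $\lambda_1=N-b$ with $b\le N/3$, then $d_\lambda\ge\binom{N-b}b\ge2^b$. If the first row and the first column are both shorter than $2N/3$, then $d_\lambda\ge e^{cN}$. For both facts see \cite[\S2]{LS}. Transposed partitions contribute equally because $R$ is even. Hence
\begin{equation}\label{eq:levels}
\sum_{\lambda\vdash N}d_\lambda\E_Y\chi_\lambda(R)=2\sum_{0\le b\le B}\Xi_b(Y)+O(2^{-B/2}),\qquad\Xi_b(Y):=\sum_{\lambda_1=N-b}d_\lambda\E_Y\chi_\lambda(R).
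\end{equation}
As $\Xi_0=1$, parts (a) and (b) will follow from
\begin{equation}\label{eq:Xi}
|\Xi_b(Y)|\le n^{\beta(Y)}(Cn^{-0.12})^b\qquad(1\le b\le B).
\end{equation}

\emph{Step 3: a formula for $\Xi_b$.} Consider the permutation representation of $S_N$ on $b$-tuples of distinct points of $\Omega_0$. A partition $\lambda=(N-b,\mu)$ occurs in it $d_\mu$ times, and $d_\lambda\le\binom Nbd_\mu$. Let $K$ be the sum of the isotypic projections for these $\lambda$, weighted by $d_\lambda/d_\mu$. Then
\[
\Xi_b=\E_Y\sum_xK(x,xR),\qquad\|K\|\le n^b/b!,
\]
and $K(x,y)$ depends only on the equalities among the entries of $x$ and $y$. Extend $K$ by zero to tuples with repeated entries. The $\lambda$ in question do not occur on $(b-1)$-tuples, so the sum of $K(x,y)$ over any one entry of $y$ is zero.

Suppose that $y$ has $r\ge1$ entries that do not appear in $x$, and sum over one of them. At least $n/2$ terms equal $K(x,y)$, and the $r$ remaining terms have only $r-1$ such entries. By induction $|K(x,y)|\le\|K\|\,r!\,(2/n)^r$, whence
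\begin{equation}\label{eq:K}
|K(x,y)|\le\frac{n^b}{b!}\sum_{\pi\in S_b}\prod_{i=1}^b\Big(\ind_{y_i=x_{\pi(i)}}+\frac2n\Big).
\end{equation}
With $x^l$ ranging over $b$-tuples of distinct points of $\Omega_l$, we also have
\begin{equation}\label{eq:centered}
\Xi_b=\sum_{x^0,\dots,x^{4g}}K(x^0,x^{4g})\,\E_Y\prod_{l=1}^{4g}\prod_{i=1}^b\Big(\ind_{x_i^{l-1}\sigma_l=x_i^l}-\frac1n\Big).
\end{equation}
Indeed, on summing over $x^{4g},x^{4g-1},\dots$ in turn, the vanishing sums remove every term containing a factor $1/n$.

\emph{Step 4: proof of \eqref{eq:Xi}.} Take absolute values in \eqref{eq:centered}, insert \eqref{eq:K} and expand its product. At the cost of a factor $(2n)^b$, we may fix $\pi$ and the set of indices $i$ for which $2/n$ is chosen. Call these indices \emph{broken}. For unbroken $i$, merge the positions $(4g,i)$ and $(0,\pi(i))$.

We regard the positions $(l,i)$ as corners of polygons, with labels $x_i^l$. The \emph{side} joining $(l-1,i)$ to $(l,i)$ proposes an arrow for one of the generators. It has two \emph{halves}, one at the tail of that arrow and one at its head. There are $8gb$ halves in all. Since each $x^l$ has distinct entries, an arrow is proposed by at most two sides. A side is \emph{old} if its arrow is an edge of $Y$. Otherwise it is \emph{paired} or \emph{single}, according as its arrow is proposed twice or once. The tail half of a single side is \emph{in conflict} if another arrow of the same generator, proposed or in $Y$, has the same tail. The same definition applies to heads.

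For each generator $s$, expand all factors in \eqref{eq:centered} except those of the $u\le2b$ single sides without conflict. A term that prescribes $j$ further arrows has expectation either zero or
\[
\pm n^{-j-u}\sum_{\xi\in\{0,1\}^u}(-1)^{|\xi|}\frac{\Theta(\ee_s)}{\Theta(\ee_s+j+|\xi|)}.
\]
By \eqref{eq:diff}, the expectation in \eqref{eq:centered} is thus at most $C^b$ times a factor $n^{-1}$ for each pair and each single side, and a further $n^{-0.15}$ for each single side without conflict.

Now fix the status of all sides and halves ($C^b$ choices), the pairing (at most $B$ choices per pair), and the edges of the old sides (at most $B$ choices each). Share all these factors among the halves. Give each half an extra factor $n^{0.07}$, to be compensated by an overall $n^{-0.56gb}$. The resulting exponents of $n$ are as follows; the last entry applies to each of the two loose ends created by a broken index.
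\[
\begin{array}{ccccc}
\text{paired}&\text{old}&\text{single}&\text{single, in conflict}&\text{broken end}\\\hline
-0.0925&0.245&-0.505&-0.355&-0.5
\end{array}
\]

It remains to sum over the labels. Gluing paired sides groups the corners into \emph{fans}. The corners of a fan share a label, and their types follow the cyclic order around the vertex of $\Sigma$. A fan is either closed, or has two ends, each of which is old, single or broken. We add up the exponents in each fan, including the choice of its label.
\begin{itemize}
\item A closed fan has at least $16$ paired halves. Its total is at most $1-1.48<0$.
\item An open fan with no old end and no conflict has total at most $1-0.5-0.5=0$.
\item Consider an open fan with a conflict and no old end. If the conflict is with a half in the same fan, then the fan goes all the way round the vertex. It has at least $14$ paired halves, and its total is negative. Otherwise its label is a vertex of $Y$ or the label of another fan. Label the fans of this last kind after all the others. At most half of them receive a fresh label, so each costs $C\sqrt{nB}=Cn^{0.675}$ on average. The total is at most $0.675-0.71<0$.
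\item A fan with an old end has its label determined. If only one end is old, the total is at most $0.245-0.355<0$.
\item A fan with two old ends and $m$ corners fills a gap of size $m$, and different fans fill different gaps. Its total is $0.49-0.185(m-1)$. This is negative for $m\ge4$, and at most $0.08(6-m)$ for $m=2,3$. If $m=1$, two old sides are consecutive and the edge of one determines that of the other. Closed chains of sides have length at least $8$, so we have overcounted by at least $B^{7/8}$ for each such fan. The total $0.49$ may thus be replaced by $0.19<0.08\cdot5$.
\end{itemize}
Altogether $|\Xi_b|\le C^bn^{b-0.56gb+\beta(Y)}$, which gives \eqref{eq:Xi} since $g\ge2$.

\emph{Step 5: proof of (c).} All the $Y_\xi$ have the same number of tiles, hence the same $N$ and $K$. By \eqref{eq:frob} and \eqref{eq:levels}, we must bound
\[
\sum_{b\le B}\sum_\xi(-1)^{|\xi|}\Theta_{Y_\xi}\Xi_b(Y_\xi).
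\]
The error $2^{u-B/2}$ is acceptable because $u\le Cn^{0.34}$. For any fixed $\epsilon>0$, the terms with $b>\epsilon u$ contribute $O(n^{-cu})$ by \eqref{eq:Xi}.

For $b\le\epsilon u$, use \eqref{eq:centered} without the terms $-1/n$, and group the summands into at most $n^{Cb}$ patterns. A pattern records which positions sit at which vertices of $Y_\xi$, and the equalities among the other positions. It touches at most $(4g+1)b$ seams. Fix $\xi$ on those seams. Whether the pattern is compatible with $Y_\xi$ does not depend on the remaining coordinates of $\xi$. Nor do its value of $K$, its number $v'$ of new points, or its numbers $e_s'$ of new arrows. A compatible pattern contributes
\[
K\,n^{v'-\sum_se_s'}\,\frac{\Theta(\vv+v')\Theta(\ff)}{\prod_s\Theta(\ee_s+e_s')}
\]
to $\Theta_{Y_\xi}\Xi_b(Y_\xi)$, and $\vv$ and $\ee_s$ are affine in $\xi$ with bounded slopes. Applying \eqref{eq:diff} to the untouched seams bounds the alternating sum by $C^{u+1}n^{Cb-0.15u}$. Taking $\epsilon$ small completes the proof.
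\end{proof}

\subsection{Hulls}

We first show that hulls in $\Sigma_n$ are not too large.

\begin{lem}\label{lem:patches}
The sum of $1/|\operatorname{Aut}Y|$ over the patches $Y$ with at most $v$ tiles and Euler characteristic $\chi$ is at most $C^vv^{-\chi}$.
\end{lem}

\begin{proof}
Take a connected patch with $v_i$ tiles and Euler characteristic $\chi_i$. Remove one tile if it is a closed surface, and then collapse tiles through boundary edges. This leaves a graph on the same vertices, of rank at most $2-\chi_i$. The patch is recovered from this graph and the list of its corners by reversing the collapses. Choosing a spanning tree and then the other edges gives at most $C^{v_i}v_i^{2-\chi_i}\le(2C)^{v_i}v^{1-\chi_i}$ possibilities. Patches with $m$ components therefore contribute at most $C^vv^{m-\chi}/m!$. Now sum over $m$.
\end{proof}

\begin{lem}\label{lem:small}
With probability at least $1-\exp(-n^{0.34})$, every set of at most $n^{0.336}$ tiles of $\Sigma_n$ has a hull with at most $n^{0.34}$ tiles.
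\end{lem}

\begin{proof}
For a patch $Y$ put $\Psi(Y)=4g\chi(Y)+\sum(4g-2-m)_+$, where $m$ runs over the sizes of the gaps. Then $0.64\chi+\beta\le0.16\Psi/g$. The number of gaps equals the number of boundary edges, and their sizes add up to $4g(\vv-\ff)$. It follows that
\[
\Psi=\vv_1-(4g-4)\ee_2,
\]
where $\vv_1$ counts the vertices with exactly one corner in $Y$, and $\ee_2$ counts the edges with both sides in $Y$.

The hull is built by repeatedly filling a gap of size less than $2g$. Suppose that such a step adds $j<2g$ distinct tiles. Going round the gap is a non-backtracking walk from $Y$ back to $Y$ through these tiles, so $\ee_2$ increases by at least $j+1$. Each new tile now has two consecutive sides counted by $\ee_2$, so $\vv_1$ increases by at most $(4g-3)j$. Thus $\Psi$ changes by at most $j-(4g-4)\le-1$.

If the conclusion fails, stop when the number of tiles first exceeds $n^{0.34}$. This gives a patch in $\Sigma_n$ with at most $v=2n^{0.34}$ tiles and $\Psi\le-cv$. In particular $\chi<0$. By Lemma \ref{lem:patches} and Proposition \ref{prop:emb}(a), the expected number of such patches is at most $C^v\max n^{0.64\chi+\beta}\le C^vn^{-cv}$.
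\end{proof}

A \emph{system} is a map $f:D\to Y$, where $D$ is a disjoint union of pieces and $Y$ is a convex patch equal to the hull of $f(D)$. The images of the first and last tiles of the galleries of the pieces are called \emph{marked}.

\begin{lem}\label{lem:strips}
Let $f:D\to Y$ be a system with $j$ pieces. Then $Y$ can be cut along disjoint seams of bounded length, called necks, into parts called chunks and strips, with the following properties.
\begin{enumerate}
\item[(a)] Each neck separates a chunk from a strip. Each strip is an unmarked disc with two necks. An unmarked chunk that is a disc has at least three necks.
\item[(b)] The chunks contain at most $C(2j-\chi(Y))$ tiles in total.
\item[(c)] Each strip is crossed by the gallery of some piece, and lies within bounded distance of each such crossing. If it is crossed only once, then $f$ is a homeomorphism over the strip outside a bounded neighborhood of its necks.
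\end{enumerate}
\end{lem}

\begin{proof}
Put $\omega=2j-\chi(Y)\ge j$. For a component of $Y$, let $Q\subset\tilde Y$ be the set of centers of the lifts of marked tiles, and let $Z$ be its closed convex hull. A \emph{chord} is a segment with both ends in $Q$. Every lifted piece is within bounded distance of a chord. By Lemma \ref{lem:walls} and the minimality of $Y$, the set $\tilde Y$ is within bounded distance of $Z$. Since $Z$ is the closure of a union of triangles with vertices in $Q$, there is a constant $r_0$ such that every point of $\tilde Y$ is within $r_0$ of a chord. The boundary of $Z$ is geodesic away from $Q$. By Gauss--Bonnet, the images of the sets $Z$ in $Y$ have total area $O(\omega)$.

Fix a large constant $\rho$. Call $x\in\tilde Y$ \emph{thick} if the ball $B(x,\rho)$ meets $Q$, or if $Z\cap B(x,\rho)$ contains a right triangle with legs of length $1$. Such a triangle projects to $Y$ with bounded multiplicity. So the thick points of $Y$ are covered by $O(\omega)$ balls of radius $2\rho$.

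Suppose that $x$ is not thick, and let $\alpha$ be a chord within $r_0$ of $x$. Then $Z\cap B(x,\rho/3)$ is within distance $1$ of $\alpha$, so $\tilde Y\cap B(x,\rho/4)$ is within $r_0+1$ of $\alpha$. A wall transversal to $\alpha$ near $x$ therefore meets $\tilde Y$ in a segment of length at most a constant $C_1$ independent of $\rho$. This segment embeds in $Y$. Otherwise some nontrivial deck transformation $\delta$ of $\tilde Y$ would move $x$ by a distance bounded independently of $\rho$, and its axis, which lies in $Z$, would pass near $x$. After applying a power of $\delta$, some point of $Q$ projects to the axis near $x$. That point lies outside $B(x,\rho)$, so it spans with the axis a triangle which makes $x$ thick.

Choose a maximal disjoint family of seams of length at most $C_1$ whose lifts separate two points of $Q$, and call them necks. By the last paragraph, every point that is not thick is within bounded distance of a neck. Cut along the necks. A resulting part is \emph{plain} if it is an unmarked disc with two necks. No unmarked disc has fewer necks. If $\deg$ is the number of neck sides of a part, then the numbers $\deg/2-\chi$ add up to $-\chi(Y)$. This number is $0$ for a plain part, at least $\deg/6$ for any other unmarked part, and at least $\deg/2-1$ for a marked part. So the parts that are not plain have $O(\omega)$ necks, and hence $O(\omega)$ tiles.

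Merge consecutive plain parts into strips, and merge adjacent remaining parts into chunks. A chord or a gallery that enters a strip must leave by the other neck, because it crosses each wall at most once. Since necks have bounded length, all such crossings are within bounded distance of one another. The strip is thus within bounded distance of each of them. We may therefore absorb all strips shorter than a large constant into the chunks, and (a) and (b) hold.

If no gallery crossed a strip, $f(D)$ would meet it only near its necks. Deleting the tiles between two transversal walls in its middle would leave a smaller convex patch containing $f(D)$, which is impossible.

Finally, let a strip be crossed once, by a piece $P\subset D_\gamma$, and lift both to $\tilde\Sigma$. All other lifted pieces meet the strip only within a bounded distance $C_2$ of the necks. Suppose that a tile of the strip, far from the necks, is not in $P$. Then it is not in $D_\gamma$. So it lies outside some half-plane $\Pi$ containing the $1$-neighborhood of $[o,\gamma o]$. Along this segment, $y=\sinh d(\cdot,\partial\Pi)$ satisfies $y''=y\ge\sinh1$, and $y$ is bounded near the tile. Hence $y$ is large near both necks, and $\Pi$ contains their $C_2$-neighborhoods and all tiles touching them. Deleting the part of the strip outside $\Pi$ again contradicts the minimality of $Y$.
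\end{proof}

Fix one such decomposition for each system. Its \emph{skeleton} is the disjoint union of the chunks, together with the necks and their pairing by the strips. If there are $E$ strips, the chunks have total Euler characteristic $\chi(Y)+E$. By Lemma \ref{lem:patches}, the number of skeleta with at most $v$ tiles and a given value of $\chi(Y)$, each weighted by $1/|\operatorname{Aut}|$, is at most
\begin{equation}\label{eq:skeleta}
\sum_{E\le Cv}C^vv^{-\chi(Y)-E}(Cv)^E\le C^vv^{-\chi(Y)}.
\end{equation}
These weights are the right ones for counting systems, since no nontrivial automorphism of $Y$ fixes $f$.

Choose a tile of the skeleton next to each neck. The \emph{label} $\tau_e\in\Gamma$ of a strip $e$ is the element read through $e$ between its two chosen tiles. The skeleton and the labels give a presentation of the $\Gamma$-set of tiles of $\hat Y$. Together with $D$ and the first tile of each piece, they determine $f:D\to\hat Y$, and hence the hull $Y$.

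\subsection{Tangles}

A \emph{move} is a triple $(x,\delta,x\delta)$, where $x$ is a tile of some cover and $\delta\in\Gamma$. For a set $\mathcal S$ of moves, let $\mathcal S(x,y)\subset\Gamma$ be the set of elements read along chains from $x$ to $y$ made of moves in $\mathcal S$ and their reverses. The empty chain is allowed. We call $\mathcal S$ \emph{tame} if
\[
\#\{\delta\in\mathcal S(x,y):|\delta|\le r\}\le C_0e^{0.45r}\qquad\text{for all }x,y\text{ and }r\ge0.
\]
The constant $C_0\ge1$ depends only on $X$ and is fixed by the next lemma.

\begin{lem}\label{lem:tame}
For a suitable $C_0$, the following holds with probability tending to $1$. For every set of at most $n^{0.336}$ tiles of $\Sigma_n$, the moves made by galleries inside that set form a tame set.
\end{lem}

\begin{proof}
We work on the event of Lemma \ref{lem:small}. Let $j\le11$ and $r\le\log n$. Consider lifts of $D_{\gamma_1},\dots,D_{\gamma_j}$ to $\Sigma_n$ that start at a common tile, where all $|\gamma_i|\le r$, and whose hull has $\chi=-\kappa<0$. There are $O(e^{jr})$ choices for the $\gamma_i$. By \eqref{eq:skeleta}, there are at most $(C\kappa)^\kappa$ for the skeleton and the starting tile. Up to bounded factors, each label is read along a subgallery, so there are at most $(\log n)^{C\kappa}$ choices for the labels. Also $\kappa\le Cn^{0.34}$. By Proposition \ref{prop:emb}(b), the expected number of such lifts with $\kappa\ge\kappa_0$ is at most $e^{jr}n^{-\kappa_0+o(1)}$. This tends to zero for
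\[
(j,r,\kappa_0)=(3,\tfrac14\log n,1)\qquad\text{and}\qquad(j,r,\kappa_0)=(11,0.8\log n,9).
\]
Assume from now on that neither kind of lift exists.

If $Y\subset Y'$ are connected convex patches with different fundamental groups, then $\chi(Y')<\chi(Y)$. This is clear if $\chi(Y)\ge0$, and otherwise follows by comparing the areas of their nested convex cores. Fix tiles $x,y$, and let $\mathcal N(r)$ be the set of $\gamma$ with $x\gamma=y$ and $|\gamma|\le r$. Choose elements of $\mathcal N(r)$ one at a time, so that the gallery of each, started at $x$, leaves the hull of the previous discs. Each choice enlarges the fundamental group, so after $i$ choices the hull has $\chi\le2-i$.

For $r=\frac14\log n$, the process stops at a hull with $\chi\ge0$. Thus $\mathcal N(r)$ lies in a coset of a cyclic group, and $|\mathcal N(r)|\le C(1+r)$ for all $r\le\frac14\log n$. For $r=0.8\log n$, the process stops after at most ten choices, at a hull with $\chi\ge-8$. By Lemma \ref{lem:strips} this hull has $O(\log n)$ tiles, and it contains the gallery of every element of $\mathcal N(r)$. Splitting these galleries into four parts by \eqref{eq:morse}, and using the previous bound, gives $|\mathcal N(0.8\log n)|\le(\log n)^C$. This proves the required bound for $r\le0.8\log n$.

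For larger $r$, note that the gallery of any $\delta\in\mathcal S(x,y)$ stays in the hull of the given set, which has at most $n^{0.34}$ tiles. Split it into $m=\lceil r/(0.79\log n)\rceil$ parts, each reading an element of size at most $0.8\log n$. There are at most $n^{0.34(m-1)}(\log n)^{Cm}\le e^{0.45r}$ possibilities.
\end{proof}

\begin{lem}\label{lem:green}
Let $\mathcal S$ be tame and let $A$ be a finite set of tiles. The matrix $G(x,y)=\sum_{\delta\in\mathcal S(x,y)}w(\delta)$, indexed by $x,y\in A$, satisfies $\|G\|\le C\log^2(2|A|)$.
\end{lem}

\begin{proof}
Let $\mathcal O$ be the $\Gamma$-set generated by the tiles, with the moves of $\mathcal S$ as relations. For integers $r\ge0$, let $U_r=\sum_{r\le|\delta|<r+1}w(\delta)\delta$, a self-adjoint operator on $\ell^2(\mathcal O)$. Then $G=\sum_r\ind_AU_r\ind_A$.

Two balls of radius $r+1$ in $\Hy$, with centers at distance $|\delta|$, intersect inside a ball of radius $r-|\delta|/2+C$. So the coefficient of $\delta$ in $U_r^2$ is at most $Cw(\delta)$. Hence
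\[
\|\ind_AU_r\ind_A\|^2\le\|\ind_AU_r^2\ind_A\|\le C\|G\|.
\]
Tameness also gives $\|\ind_AU_r\ind_A\|\le C|A|e^{-r/20}$. Use the first bound for $r\le20\log(2|A|)$ and the second for larger $r$. This yields $\|G\|\le C\log(2|A|)\|G\|^{1/2}+C$.
\end{proof}

\subsection{Expansion of the moments}

A map $f$ defined on $D_{\gamma,S}$ is \emph{closed} if $f(T)=f(\gamma T)$. The number of closed maps to $\Sigma_n$ is $\fix\varphi_n(\gamma)$ if $S=\emptyset$, and $n^{|S|}$ otherwise. So whenever $D_\gamma$ has a joint,
\begin{equation}\label{eq:cut}
\fix\varphi_n(\gamma)-1=\sum_S(-1/n)^{|S|}\,\#\{\text{closed }f:D_{\gamma,S}\to\Sigma_n\}.
\end{equation}
A move is \emph{repeated} by $f$ if it is made by the images of two subgalleries of the gallery of $\gamma$, each contained in a piece, which have no edge crossing in common. Call $f$ \emph{tame} if its repeated moves form a tame set. Define
\[
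Z_t=\sum_{\gamma\ne1}c_t(\gamma)\sum_S(-1/n)^{|S|}\,\#\{\text{tame closed }f:D_{\gamma,S}\to\Sigma_n\}.
\]
The discs involved have $O(\Lambda)$ tiles. By \eqref{eq:trace} and \eqref{eq:cut}, uniformly on the event of Lemma \ref{lem:tame},
\begin{equation}\label{eq:traceZ}
\sum_jh_t(r_j)=(4\pi t^3)^{-1/2}+Z_t+o(1).
\end{equation}

Fix $t_1,\dots,t_p$. A \emph{configuration} is a system $f:\bigsqcup_{a=1}^pD_{\gamma_a,S_a}\to Y$, taken up to isomorphism of $Y$, in which each $\gamma_a\ne1$ has $|\gamma_a|\le2\Lambda$, each of the $p$ restrictions of $f$ is closed, and $Y$ has at most $n^{0.34}$ tiles. It is tame if each restriction is tame. The images of the $p$ copies of $T$ are the \emph{base tiles}. We write $s=\sum|S_a|$ for the number of cuts, and call $\kappa=s-\chi(Y)$ the \emph{order}.

Every map to $\Sigma_n$ factors uniquely as a system followed by an embedding. By Lemma \ref{lem:small}, hulls with more than $n^{0.34}$ tiles contribute at most $\exp(C\Lambda-n^{0.34})$ to the moment. Therefore
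\[
\E\prod_aZ_{t_a}=\sum_{\text{tame configurations}}(-1/n)^s\,\E\emb(Y)\prod_ac_{t_a}(\gamma_a)+o(1).
\]

A joint is \emph{free} if it has an open neighborhood $U$ in the domain of $f$ (containing both copies, if the joint is cut) such that $f$ maps $U$ homeomorphically onto an open subset of $Y$, and $f^{-1}(f(U))=U$. A free joint can be \emph{flipped}, that is, cut or reglued in the domain and in $Y$ at the same time. The result is again a configuration. Indeed, for a set of tiles containing the image of $f$, convexity is automatic at the vertices of the joint and is unaffected elsewhere. Flips commute and preserve the set of free joints.

Flips also preserve tameness. Two subgalleries that make the same move lift to paths in $\tilde Y$ with the same ends. If one crosses an uncut free joint, the other must cross its image, and so must share that crossing. Thus repeated moves never involve free joints.

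Call a configuration \emph{reduced} if no free joint is cut. Each class under flips contains exactly one reduced configuration. Let $u$ be its number of free joints, and let $\varpi$ be the sum of $(-1/n)^s\E\emb(Y)$ over its class. By Proposition \ref{prop:emb}(c),
\begin{equation}\label{eq:reduced}
\E\prod_aZ_{t_a}=\sum_{\text{tame reduced}}\varpi\prod_ac_{t_a}(\gamma_a)+o(1),\qquad|\varpi|\le Cn^{-\kappa-cu}.
\end{equation}

\begin{lem}\label{lem:order}
A reduced configuration has $\kappa\ge0$ and $s\le4(\kappa+p)$. At most $3\kappa+2p$ of its strips are crossed more than once. If $3\kappa+2p$ strips are crossed exactly twice, then $s=0$, all chunks are discs, and the chunks, strips and galleries form a diagram of order $\kappa$.
\end{lem}

\begin{proof}
A component of $Y$ that contains $m$ pieces and $b$ base tiles contributes $m-b-\chi$ to $\kappa$. Here $2(m-b)$ is its number of cut ends. A component without cut ends is not a disc, because $\gamma_a\ne1$. So $\kappa\ge0$.

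Call a piece isolated if it is alone in a component that is a disc. By minimality, it is then mapped isomorphically onto that component. Pieces containing $T$ or $\gamma_aT$ are not isolated. Two consecutive pieces cannot both be isolated, since the cut between them would be free. So at least half of the $s+p$ pieces are not isolated. Their components satisfy $m-\chi\ge m/2$, and $\sum(m-\chi)=\kappa+p$. This gives $s+p\le4(\kappa+p)$.

Form the graph whose vertices are the chunks and whose edges are the strips and the cuts. A gallery that enters a disc chunk cannot leave by the same neck unless it is cut or ends there. Hence a disc chunk without base tiles has valence at least $2$. If its valence is $2$, it meets only cuts and strips crossed once. Suppress these vertices, and let $E'$ be the number of edges that remain. Strips crossed more than once are still distinct edges. Computing the Euler characteristic gives
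\[
3\kappa+2p-E'=\sum_{\text{remaining chunks}}(\text{valence}-3\chi+2b),
\]
where $b$ counts base tiles with multiplicity. Every term is nonnegative. A term vanishes only for a disc with $(\text{valence},b)=(3,0)$ or $(1,1)$. The remaining claims follow.
\end{proof}

A reduced configuration is \emph{generic} if it has $3\kappa+2p$ strips crossed exactly twice and all its labels satisfy $|\tau_e|\ge3\sqrt L$.

\begin{lem}\label{lem:count}
The sum of $n^{-\kappa-cu}\prod_aW(\gamma_a)$ over the tame reduced configurations of order $\kappa$ is at most $C^{\kappa+1}(\kappa+1)^{-\kappa/4}$. For fixed $\kappa$, those that are not generic contribute $o(1)$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:strips} and \ref{lem:order}, both $s$ and the number of tiles in chunks are at most $v=C(\kappa+1)$. Divide the gallery of each $\gamma_a$ into \emph{steps} of three kinds: crossings of an edge inside a chunk, crossings of a whole strip from chunk to chunk, and \emph{jumps} across a cut. The skeleton and the labels determine a list of possible steps of the first two kinds, with boundedly many at each tile. A step is \emph{early} if it is a jump, or one of the first three occurrences of that step in the gallery of $\gamma_a$. There are $O(v)$ early steps. We choose a configuration in four stages.

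\emph{The skeleton.} Choose $s$ and the skeleton. For each $a$, record the number of early occurrences of each listed step, the base tile, and the numbers $m_x,m_x'$ of jumps leaving and entering each tile $x$. By \eqref{eq:skeleta}, the weighted number of choices is at most $C^vv^{\kappa-s}$. These data determine which strips are crossed once, twice, or at least three times.

\emph{The jumps.} For each $a$, number the departures and the arrivals at each tile. Match departures with arrivals, and choose the element read by each jump. There are at most $(4g)^ss!\le C^vv^s$ choices in all. Because of the numbering, each gallery will be produced $\prod_xm_x!\,m_x'!$ times.

\emph{The rest of the galleries.} Suppose for the moment that the labels are fixed. By \eqref{eq:morse}, $w(\gamma_a)$ is at most $C^v$ times the product of $w$ over the early steps and over the runs between them. Let $\mathcal S_a$ be the set of steps that occur at least three times in the gallery of $\gamma_a$. This set is determined by the data already chosen. It consists of repeated moves, so it is tame whenever those data come from a tame configuration. A run from $y$ to $x$ reads an element of $\mathcal S_a(y,x)$.

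Add a dummy early step at the base tile, and let the $i$-th of the $J$ early steps go from $x_i$ to $y_i$. To specify the gallery and its cuts, it suffices to say which early step follows which, and what each run reads. With $G$ as in Lemma \ref{lem:green}, the total weight of the runs is therefore at most
\[
\sum_{\pi\in S_J}\prod_iG(y_i,x_{\pi(i)})\le\|G\|^J\prod_x(\nu_x!\,\nu_x'!)^{1/2},
\]
where $\nu_x$ and $\nu_x'$ count the early steps leaving and entering $x$. This is the permanent inequality of \cite{MN}: the left side is $J!$ times a matrix coefficient of $G^{\otimes J}$ between two symmetrized tensors, whose squared norms are $\prod\nu_x!/J!$ and $\prod\nu_x'!/J!$. Since $\nu_x\le m_x+C$ and $\nu_x'\le m_x'+C$, the factorials are cancelled, up to $C^v$, by the multiplicity from the previous stage. By Lemma \ref{lem:green}, this stage costs at most $(C\log2v)^{Cv}$.

\emph{The labels.} It remains to sum the weights of the early steps over the labels. A strip crossed at least three times gives $\sum_\tau w(\tau)^3=O(1)$. By Lemma \ref{lem:strips}(c), a strip crossed once contains at least $c|\tau_e|-C$ free joints. The factor $n^{-cu}$ thus makes its sum $O(1)$ as well. Let $E\le3\kappa+2p$ be the number of strips crossed twice. We have
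\[
\sum_{r-1<|\tau|\le r}w(\tau)^2\le C,\qquad\sum_a|\gamma_a|\ge c\sum_e|\tau_e|.
\]
So the Gaussian factors in $W$ and \eqref{eq:gauss} bound the sum over these labels by $(CL/\sqrt E)^E$.

Since $\kappa\le Cn^{0.34}$, this last bound is largest at $E=3\kappa+2p$. The total is at most
\[
L^{-2p}n^{-\kappa}\,v^\kappa\,(C\log2v)^{Cv}\left(\frac{L}{\sqrt{\kappa+1}}\right)^{3\kappa+2p}\le C^{\kappa+1}(\kappa+1)^{-\kappa/4},
\]
because $L^3/n$ is constant. For fixed $\kappa$, a configuration that is not generic has $E<3\kappa+2p$ or has a short label. Either case saves a factor $L^{1/2}$.
\end{proof}

\subsection{The main term}

\begin{prop}\label{prop:moments}
For all $t_1,\dots,t_p>0$ we have $\E[Z_{t_1}\cdots Z_{t_p}]\to\mathcal M(t_1,\dots,t_p)$.
\end{prop}

\begin{proof}
By \eqref{eq:kbound}, \eqref{eq:reduced} and Lemma \ref{lem:count}, it suffices to find the limit of the contribution of each fixed order $\kappa$. Constants may now depend on $\kappa$.

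\emph{Step 1: configurations and labelled diagrams.} A \emph{labelling} of a diagram $\mathcal D$ of order $\kappa$ assigns $\tau_e\in\Gamma$ to each oriented edge, with the inverse assigned to the reverse edge. The $a$-th walk then reads an element $\gamma_a$. Given $\delta_v\in\Gamma$ at each vertex, with $\delta_v=1$ at the leaves, we may replace $\tau_e$ by $\delta_v\tau_e\delta_{v'}^{-1}$ for each edge $e$ from $v$ to $v'$. This is a free action of $\Gamma^{2\kappa+p}$ that preserves the $\gamma_a$. We call its orbits \emph{classes}.

A \emph{drawing} is a choice of points $x_v\in\Hy$, lying in $\F$ at the leaves. The edge $e$ is drawn as the geodesic from $x_v$ to $\tau_ex_{v'}$. This defines lengths $\ell_e$, and a triple of directions $\theta_v$ at each trivalent vertex. Fix a small $\theta_1>0$. A drawing is \emph{straight} if all $\ell_e\ge\sqrt L$ and all angles are at least $\theta_1$. A class is straight if it has a straight drawing. We consider only classes with all $|\gamma_a|\le2\Lambda$, since the others have weight zero.

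A straight drawing lifts to an equivariant embedding in $\Hy$ of the universal covering tree of each component of $\mathcal D$, in which all paths are uniform quasi-geodesics. The same is then true of the corresponding tree in $\tilde\Sigma$, with vertices at centers of tiles. The walks lift to paths between leaves of this tree. Call the geodesics of $\tilde\Sigma$ with the same ends \emph{strands}. Each strand is surrounded by a translate of some $D_{\gamma_a}$.

A strand passes within $o(1)$ of the midpoint of each edge it follows. At each trivalent vertex, three strands make the three turns. Each side of a hyperbolic triangle is within $\log(1+\sqrt2)<1$ of the other two. Hence every point of a strand is within distance $1$ of another strand, and the translated discs have connected union. Take the hull of their image in the quotient by the fundamental group of the component. This gives a configuration with no cuts, no free joints, and $\chi(Y)=-\kappa$. By Lemma \ref{lem:walls}, $Y$ stays within bounded distance of the graph, so it has $O(\Lambda)$ tiles.

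This configuration is tame. Indeed, two of its tiles are joined in $Y$ by at most one element with $|\delta|\le c\sqrt L$, and by at most $Ce^{Cr/\sqrt L}$ elements with $|\delta|\le r$. By Proposition \ref{prop:emb}(b), it has $\varpi=(1+o(1))n^{-\kappa}$.

The configuration determines the leaves of the trees. It therefore determines the trivalent vertices up to bounded distance, as the centers of triangles spanned by leaves. Since the edges are long, it determines the diagram and the class.

Conversely, a generic configuration gives a diagram by Lemma \ref{lem:order}. Label it using one tile in each chunk, taking the base tiles at the leaves. Every turn is made by a gallery, so \eqref{eq:morse} bounds the angles from below. If $\theta_1$ is small, the class has a straight drawing with all $\ell_e\ge2\sqrt L$, and the construction above returns the given configuration. Thus the straight classes inject into the tame reduced configurations of order $\kappa$, and the image contains all the generic ones.

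\emph{Step 2: averaging over drawings.} Let $\psi\ge0$ be a continuous function on triples of directions, invariant under rotations and reflections, and supported where all angles are at least $\theta_1$. Normalize it by $\int_\Hy\psi(\theta(x))\dd x=1$, where $\theta(x)$ is the triple of directions from $x$ to three distinct boundary points. The choice of these points does not matter.

For a class and fixed positions of the leaves, consider
\[
\int_{\Hy^{2\kappa+p}}\prod_v\psi(\theta_v)\prod_e\ind_{\ell_e\ge\sqrt L}\dd x.
\]
This vanishes unless the class is straight. Any two straight drawings are within bounded distance of each other. On such a bounded set, $\theta_v$ is within $o(1)$ of the directions from $x_v$ to three fixed boundary points. So the integral is always at most $1+o(1)$, and it equals $1+o(1)$ for generic configurations. By Lemma \ref{lem:count}, inserting it as a weight changes our sum by $o(1)$. After unfolding the action of $\Gamma^{2\kappa+p}$, the contribution of $\mathcal D$ is, up to $o(1)$,
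\begin{equation}\label{eq:unfold}
n^{-\kappa}\int_{\F^{2\kappa+2p}}\ \sum_{(\tau_e):\,\ell_e\ge\sqrt L}\ \prod_v\psi(\theta_v)\prod_{a=1}^pk_{t_a}(d(x_a,\gamma_ax_a))\dd x,
\end{equation}
where $x_a$ is the position of leaf $a$.

\emph{Step 3: evaluation.} By the hyperbolic law of cosines, $d(x_a,\gamma_ax_a)$ is the sum of the $\ell_e$ along the walk, plus $2\log\sin(\vartheta/2)$ for each turn through an interior angle $\vartheta$, plus $o(1)$. Let $\Delta(\theta)$ be the product of $\sin(\vartheta/2)$ over the three angles of a triple $\theta$. Each edge is used twice and each turn once, so
\[
\prod_ae^{-d(x_a,\gamma_ax_a)/2}=(1+o(1))\prod_ee^{-\ell_e}\prod_v\Delta(\theta_v)^{-1}.
\]
For fixed positions, the sums over the different $\tau_e$ are independent. Give $\tau_e$ the weight $L^{-1}e^{-\ell_e}$. By Theorem \ref{thm:equi} and partial summation, the joint distribution of $s_e=\ell_e/L$ and the two end directions converges vaguely to $\frac\pi V\dd s_e$ times the uniform probability measure on $S^1\times S^1$. Using \eqref{eq:kasymp}, with \eqref{eq:kbound} for domination, we find that \eqref{eq:unfold} converges to
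\begin{equation}\label{eq:limit}
\Big(\frac{L^3}n\Big)^\kappa\Big(\frac\pi V\Big)^{3\kappa+2p}V^{2\kappa+2p}\,\mathcal I^{\,2\kappa+p}\int\prod_aF_{t_a}(\ell_a(s))\dd s,\qquad\mathcal I=\int\frac{\psi(\theta)}{\Delta(\theta)}\frac{\mathrm d^3\theta}{(2\pi)^3}.
\end{equation}

To compute $\mathcal I$, view $\theta$ as an ideal triangle in the disc model. The measure $\mathrm d^3\theta/\Delta(\theta)$ is invariant under isometries. On each of the two cyclic orders it is thus a multiple of the Haar measure $\mathrm dx\dd\vartheta$, where $x$ is the center of the triangle and $\vartheta$ is the direction of its first vertex. Two perpendicular unit translations and the unit rotation act on the boundary circle by the vector fields $\sin\vartheta$, $\cos\vartheta$ and $1$. At an equilateral triple their determinant is $3\sqrt3/2$, while $\Delta=3\sqrt3/8$. So the multiple is $4$. By unimodularity and the normalization of $\psi$,
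\[
\mathcal I=\frac{2\cdot4\cdot2\pi}{(2\pi)^3}=\frac2{\pi^2}.
\]
The constant in front of the integral in \eqref{eq:limit} is therefore $2^p\big(4L^3/(\pi Vn)\big)^\kappa=2^p$. So \eqref{eq:limit} is exactly the term of $\mathcal D$ in $\mathcal M(t_1,\dots,t_p)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $y_j=L^2r_j^2=L^2(\lambda_j^{\new}(X_n)-\frac14)$. The heat trace of $X_n$ is at most $n$ times that of $X$, so $\sum_j(1+|r_j|)^{-4}=O(n)$. By \eqref{eq:h}, the real $r_j$ contribute at least $-o(1)$ to $\sum_jh_1(r_j)$. If $r_j=i\sigma$ with $\sigma>0$, then
\[
h_1(r_j)=\int\Phi_1(u)\cosh(\sigma u)\dd u\ge ce^{\sigma L}.
\]
On the event of Lemma \ref{lem:tame}, equation \eqref{eq:traceZ} therefore gives $e^{\sigma L}\le C(1+|Z_1|)$ for every such $\sigma$. By Proposition \ref{prop:moments}, $\E Z_1^2$ is bounded.

Let $\mathcal E_n$ be the event that the conclusion of Lemma \ref{lem:tame} holds and $y_1\ge-\log n$. We have just shown that $\Pb(\mathcal E_n)\to1$. On $\mathcal E_n$ the estimate \eqref{eq:h} applies to every $r_j$, so \eqref{eq:traceZ} becomes
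\[
\sum_je^{-ty_j}=(4\pi t^3)^{-1/2}+Z_t+o(1)
\]
for each $t>0$. Together with Proposition \ref{prop:moments}, this verifies the hypotheses of Lemma \ref{lem:criterion}. Since $L^3=\pi^2(g-1)n$, the theorem follows.
\end{proof}

\end{document}
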